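\documentclass[12pt,leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F_2}
\newcommand{\HH}{\mathbb H}
\newcommand{\PPP}{\mathcal P}
\newcommand{\CCC}{\mathcal C}
\newcommand{\ep}{\varepsilon}

\title{Poincar\'e duality groups acting on hyperbolic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every three-dimensional Poincar\'e duality subgroup of a word
hyperbolic group is the fundamental group of a closed hyperbolic $3$-manifold.
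More generally, we establish Wall's conjecture for all orientable
three-dimensional Poincar\'e duality groups which act properly on a Gromov
hyperbolic space of bounded geometry. Neither cocompactness nor finite
presentability is assumed.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{$PD_3$ group} is a group whose homology and cohomology satisfy, for all
coefficient modules, the Poincar\'e duality of a closed aspherical
$3$-manifold. It is expected that this property alone recognizes the
fundamental groups of such manifolds, see \cite{Wall} for a survey. The
analogous statement fails in dimension four \cite{OAI4}.

\begin{conj}[Wall]\label{conj:wall}
Every $PD_3$ group is the fundamental group of a closed aspherical
$3$-manifold.
\end{conj}

This is the algebraic counterpart of the recognition problems for Kleinian
groups studied by Ha\"{\i}ssinsky \cite{Ha}. He proved that a group which embeds
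quasi-isometrically into $\HH^3$ is virtually Kleinian, and gave criteria for a
word hyperbolic group with planar boundary to be so; see also \cite{HL}. The
central problem left open in \cite{Ha}, the Cannon conjecture, has recently
been solved.

\begin{theorem}[OpenAI, \cite{OAI}]\label{thm:cannon}
A word hyperbolic group with boundary homeomorphic to $S^2$ acts properly and
cocompactly by isometries on $\HH^3$.
\end{theorem}

A word hyperbolic $PD_3$ group has boundary $S^2$ \cite{BM}, so Conjecture
\ref{conj:wall} now holds for these groups. For groups without $\Z^2$
subgroups, what remains is to prove that they are word hyperbolic. The purpose
of this paper is to do so whenever the group acts properly on a hyperbolic space
of bounded geometry, however distorted its orbits may be.

\subsection{Characterizations of three-manifold groups}

\subsubsection{Subgroups of hyperbolic groups}
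Hyperbolicity does not pass to subgroups. There are finitely presented
counterexamples \cite{Br}, and even counterexamples with a finite classifying
space of dimension four \cite{IMM}. Our first result says that none of them is
a $PD_3$ group.

\begin{theorem}\label{thm:sub}
A group is the fundamental group of a closed hyperbolic $3$-manifold if and
only if it is a $PD_3$ group and embeds into a word hyperbolic group.
\end{theorem}

\begin{corollary}\label{cor:normal}
A normal $PD_3$ subgroup of a word hyperbolic group has finite index.
\end{corollary}

\subsubsection{Proper actions}
We say that a proper geodesic Gromov hyperbolic space has \emph{bounded
geometry} if there are $R>r>0$ and $N$ such that every ball of radius $R$ is
covered by $N$ balls of radius $r$. A \emph{toral $PD_3$ pair} $(G,\PPP)$ is a
three-dimensional Poincar\'e duality pair whose boundary $\PPP$ is a finite,
possibly empty, family of subgroups isomorphic to $\Z^2$, cf.\ \S\,\ref{sec:dual}.
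All actions are by isometries.

\begin{theorem}\label{thm:main}
Let $(G,\PPP)$ be an orientable toral $PD_3$ pair. If $G$ acts properly on a
hyperbolic space of bounded geometry, then $G$ is the fundamental group of a
compact aspherical $3$-manifold whose boundary tori represent $\PPP$.

Unless $G$ is virtually nilpotent, this manifold is obtained by gluing
hyperbolic manifolds of finite volume and interval bundles along tori.
\end{theorem}

\begin{corollary}\label{cor:classes}
Conjecture \ref{conj:wall} holds for an orientable $PD_3$ group in each of the
following cases:
\begin{enumerate}
\item it is a discrete subgroup of the isometry group of a real, complex,
quaternionic or octonionic hyperbolic space;
\item it is the fundamental group of a complete Riemannian manifold, of any
dimension, with pinched negative curvature;
\item it embeds into a group which is hyperbolic relative to finitely many
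finitely generated virtually nilpotent subgroups.
\end{enumerate}
\end{corollary}

\begin{rmk}
We do not settle Conjecture \ref{conj:wall} in general. Every finitely
generated group acts properly on some proper hyperbolic space, namely its
combinatorial horoball \cite{GM}. Thus bounded geometry is exactly what
separates Theorem \ref{thm:main} from the orientable case of the conjecture.
\end{rmk}

\subsubsection{Weak hyperbolization}
A toral pair is \emph{atoroidal} if every subgroup isomorphic to $\Z^2$ is
conjugate into a member of $\PPP$. The results above are deduced from the next
statement, whose proof does not use Theorem \ref{thm:cannon}.

\begin{theorem}\label{thm:weak}
Let $(G,\PPP)$ be an atoroidal toral $PD_3$ pair, where $G$ is not virtually
nilpotent. If $G$ acts properly on a hyperbolic space of bounded geometry, then
$G$ is hyperbolic relative to $\PPP$. In particular, $G$ is word hyperbolic if
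$\PPP$ is empty.
\end{theorem}

The closest earlier result is due to Kapovich and Kleiner \cite{KK}: a $PD_3$
group acting geometrically on a CAT(0) space is word hyperbolic or contains
$\Z^2$. Their proof studies the flats of the space, and it needs the action to
be cocompact. In our setting nothing is known a priori about the intrinsic
geometry of $G$, not even that it has a Dehn function.

\subsection{Outline of the paper and of the proofs}

\subsubsection{Algebraic aspects}
Poincar\'e duality exchanges $2$-chains and finitely supported $1$-cochains. In
Section \ref{sec:dual} we use it to reduce Theorem \ref{thm:weak} to a linear
inequality for cochains. Homological criteria for hyperbolicity go back to
Gersten \cite{Ge}, and this use of duality is in the spirit of
\cite{KiKr,Ru}.

\subsubsection{Random minimal walls}
If the inequality fails, there are minimal cochains which are much larger than
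their coboundaries. Averaging their translates produces an invariant measure on
minimal \emph{walls} of the Cayley graph, which play the role of flats. The
idea of averaging large least-area fillings comes from Mosher and Oertel
\cite{MO} and Gabai \cite{Ga}.

Our measure is a local limit of finite sets in the sense of Benjamini and
Schramm \cite{BeS}, and Section \ref{sec:hyp} records what a proper action says
about such sets. In Section \ref{sec:walls} we deduce that almost every wall is
one-ended and accumulates at a single point of the ambient boundary, its
\emph{center}. Walls with different centers are then shown to be nested by an
exchange argument, as for least-area surfaces and tracks \cite{FHS,Du}. The
exchange is strict because we minimize a non-local area, a discrete analogue of
the perimeter of \cite{CRS}.

\subsubsection{Conclusion}
Section \ref{sec:ineq} derives a contradiction. If the distribution of the
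centers has no atom, then $G$ acts on an $\R$-tree and, as in \cite{KK}, the
Rips machine applies. If it has an atom, a finiteness argument in the style of
Kneser's yields a wall at bounded distance from a parabolic subgroup. Both
outcomes are excluded by duality. The main results are assembled in Section
\ref{sec:final}.

\section{Proper actions on hyperbolic spaces}\label{sec:hyp}

In this section, $G$ is a finitely generated torsion-free group with a word
metric $d$. It acts properly on a hyperbolic space $(Y,d_Y)$ of bounded
geometry with base point $o$.

The \emph{limit set} $\Lambda(S)$ of a subset $S\subset G$ is the set of
accumulation points of $So$ in $\partial Y$. It is non-empty if $S$ is
infinite. Two sequences at bounded distance from each other have the same limit
points. Hence:
\begin{equation}\label{eq:diverge}
\begin{gathered}
\text{if $\Lambda(S)\cap\Lambda(S')=\emptyset$, then for every $R$}\\
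\text{only finitely many $(x,x')\in S\times S'$ satisfy $d(x,x')\le R$.}
\end{gathered}
\end{equation}

By a theorem of Bonk and Schramm \cite{BS}, after rescaling its metric, $Y$
embeds into some $\HH^n$ with bounded additive error. Composing with the orbit
map gives a coarse embedding $j:G\to\HH^n$. In particular, the preimages of
unit balls have uniformly bounded cardinality.

For $\xi\in\partial Y$, set
$b_\xi(p,q)=\limsup_{z\to\xi}\bigl(d_Y(p,z)-d_Y(q,z)\bigr)$. This function is
equivariant, and it is a cocycle in $(p,q)$ up to a uniformly bounded error.

\subsection{Elementary subgroups}
The action on $\partial Y$ is a convergence action, and we refer to
\cite{Bow1} for the following facts. A subgroup is \emph{elementary} if it is
trivial or fixes a point of $\partial Y$. A non-trivial elementary subgroup is
of one of two types:
\begin{itemize}
\item it is infinite cyclic, generated by a loxodromic element, and has two
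limit points;
\item it is \emph{parabolic}: its limit set is one point, which is the only
fixed point of each of its non-trivial elements.
\end{itemize}
Abelian subgroups are elementary, and so are subgroups with an infinite cyclic
normal subgroup. A non-elementary subgroup contains a free group of rank two.

\begin{lemma}\label{lma:nil}
A finitely generated elementary subgroup has polynomial growth, and is
therefore virtually nilpotent.
\end{lemma}

\begin{proof}
We may assume that the subgroup $H$ is parabolic, with fixed point $\xi$. Since
it has no loxodromic element, $b=b_\xi(\cdot,o)$ is bounded on $Ho$. If $h\in H$
has length $k$ in $H$, then $o$ and $ho$ are joined by a path of length $O(k)$
on which $b$ is bounded. A geodesic $[o,ho]$ stays within distance $O(\log k)$
of this path \cite[III.H.1.6]{BH}, and it contains a point at which
$b\le -d_Y(o,ho)/2+O(1)$. Thus $d_Y(o,ho)=O(\log k)$. Using $j$, we see that the
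number of such elements is polynomial in $k$. We conclude with Gromov's theorem
\cite{Gr}.
\end{proof}

\subsection{Finite subsets}
For $S\subset G$, let $S_R$ be the graph with vertex set $S$ in which two points
are adjacent when their distance is at most $R$. Say that $x\in S$ is
\emph{$(R,N)$-branching} if $S$ contains three subsets of cardinality $N$ such
that the Gromov product $(yo\,|\,y'o)_{xo}$ is at most $R$ whenever $y$ and $y'$
are taken in two different ones.

\begin{lemma}\label{lma:finite}
For all $R\ge1$ and $\ep>0$ there is $N$ such that every finite set
$S\subset G$ has the following properties.
\begin{enumerate}
\item One can remove at most $\ep|S|$ vertices from $S_R$ so that all the
remaining components have at most $N$ vertices.
\item At most $\ep|S|$ points of $S$ are $(R,N)$-branching.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Since $j$ is a coarse embedding, $G$ has asymptotic dimension at most $n$.
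Fix an integer $L\ge (n+1)/\ep$. Cover $G$ by $n+1$ families of uniformly
bounded sets, the members of each family being more than $3LR$ apart. For each
family, with union $Q$, choose $0\le i<L$ such that at most $|S|/L$ points
$x\in S$ satisfy $iR<d(x,Q)\le(i+1)R$, and remove these points. A remaining
component which meets a member of the cover stays in its $LR$-neighborhood.

(2) We use Hutchcroft's hyperbolic version \cite[\S\,4]{Hu} of a lemma of
Benjamini and Schramm \cite{BeS}. \emph{For every $\eta>0$ there is $N'$ such
that, in any finite $1$-separated set $S'\subset\HH^n$, all but at most
$\eta|S'|$ points $v$ have the following property: there are two half-spaces at
distance at least $1/\eta$ from $v$ whose union contains all but at most $N'$
points of $S'$.}

Let $S'$ be a maximal $1$-separated subset of $j(S)$. Map each $x\in S$ to a
point $v(x)\in S'$ within distance $1$ of $j(x)$. The fibers of $v$ have at most
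$M$ points, where $M$ does not depend on $S$. Assume that $v(x)$ has the
property above, and consider three subsets of $S$ with more than $MN'$ points
each. Each of them has a point whose image lies in one of the two half-spaces,
so two of these images lie in the same half-space. By convexity, the Gromov
product at $xo$ of the corresponding points is at least $1/\eta-O(1)$. It
suffices to take $\eta$ small with respect to $R$, $\ep$ and $M$.
\end{proof}

\section{Poincar\'e duality}\label{sec:dual}

We follow Bieri and Eckmann \cite{BE} and use coefficients over $\F$, so that
orientations play no role. If $(G,\PPP)$ is a $PD_3$ pair, then $G$ is of type
$FP$, and the cap product with the fundamental class gives isomorphisms
\[
H^k(G;M)\cong H_{3-k}(G,\PPP;M),\qquad H^k(G,\PPP;M)\cong H_{3-k}(G;M)
\]
for every $\F G$-module $M$. They identify the two long exact sequences of the
pair. The cohomological dimension of $G$ is $3$ if $\PPP$ is empty and $2$
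otherwise. In particular, $G$ is finitely generated and torsion-free.

\emph{From now on, and until the end of Section \ref{sec:ineq}, $(G,\PPP)$
satisfies the assumptions of Theorem \ref{thm:weak}.} By Lemma \ref{lma:nil},
$G$ is non-elementary, hence non-amenable.

\subsection{Peripheral subgroups}
Each $P\in\PPP$ is parabolic. Let $\xi_P$ be its fixed point, and set
$\Pi=\bigsqcup_{P\in\PPP}G/P$.

\begin{lemma}\label{lma:periph}
The map $gP\mapsto g\xi_P$ is injective on $\Pi$, so $P$ is the stabilizer of
$\xi_P$. An elementary subgroup is either conjugate into a member of $\PPP$, or
is locally cyclic and meets all the conjugates of the members of $\PPP$
trivially.
\end{lemma}

\begin{proof}
Let $H\cong\Z^2$ be a subgroup and $M=\F[G/H]$. Since $H$ has infinite index,
$H_3(G,\PPP;M)\cong H^0(G;M)=0$. Therefore the map
\[
\bigoplus_{P\in\PPP}H_2(P;M)\longrightarrow H_2(G;M)=H_2(H;\F)=\F
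\]
is injective. Its source has one summand $\F$ for each $H$-orbit in $\Pi$ with
stabilizer of rank two. So $H$ fixes at most one point of $\Pi$.

If two points of $\Pi$ have the same image in $\partial Y$, their stabilizers
generate an elementary group. It is virtually nilpotent of cohomological
dimension two, so both stabilizers have finite index in it. Their intersection
is isomorphic to $\Z^2$, and the two points coincide.

An elementary subgroup which meets $gPg^{-1}$ non-trivially fixes $g\xi_P$, so
it lies in $gPg^{-1}$. If it meets all these conjugates trivially, it contains no
$\Z^2$, because the pair is atoroidal. Its finitely generated subgroups are then
cyclic by Lemma \ref{lma:nil}.
\end{proof}

\subsection{Cochains}
Fix a finite symmetric generating set $\Sigma\not\ni1$ of $G$ which contains a
basis of each $P\in\PPP$, and let $D=|\Sigma|$. The edges of the Cayley graph are
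the pairs $\{x,xs\}$ with $s\in\Sigma$, and $G$ acts freely on them on the left.

Since $G$ is of type $FP$, we may attach finitely many free orbits of $2$-cells
along circuits so as to obtain a complex $X$ with $H_1(X;\F)=0$. We include the
commutator squares of the chosen bases. Each coset in $\Pi$ is then the vertex
set of a square grid in $X$, which we call a \emph{peripheral plane}.

The chain complex of $X$ extends to a resolution $F_*$ of $\F$ by finitely
generated free $\F G$-modules. The complex of finitely supported cochains on
$F_*$ computes $H^*(G;\F G)$. We identify a chain or a cochain $a$ with its
support, and write $|a|$ for its cardinality. Every $1$-cocycle is of the form
$\delta B$, the set of edges which leave a set $B\subset G$.

A set of vertices or edges is \emph{$H$-finite} if it is contained in finitely
many orbits of the subgroup $H$.

\begin{lemma}\label{lma:nosep}
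Let $H$ be an elementary subgroup and $B\subset G$. If $\delta B$ is $H$-finite,
then $B$ or $G\setminus B$ is $H$-finite. In particular, every finite
$1$-cocycle is the coboundary of a finite set, and $G$ does not split over an
abelian subgroup.
\end{lemma}

\begin{proof}
Let $M$ be the right $\F G$-module of $H$-finite subsets of $G$. It is induced
from the $H$-module $M_0$ of all subsets of $H$. The map $g\mapsto B+Bg$ is a
derivation with values in $M$, and it suffices to show that it is inner. We
prove that $H^1(G;M)\cong H_2(G,\PPP;M)$ vanishes, using the exact sequence
\[
\bigoplus_P H_2(P;M)\to H_2(G;M)\to H_2(G,\PPP;M)\to
\bigoplus_P H_1(P;M)\to H_1(G;M).
\]
By Shapiro's lemma, $H_*(G;M)=H_*(H;M_0)$. By Mackey's formula,
$\bigoplus_PH_*(P;M)$ is the sum, over the $H$-orbits in $\Pi$, of the homology
of their stabilizers with coefficients in $M_0$.

If $H$ acts freely on $\Pi$, then $\bigoplus_PH_1(P;M)=0$. Moreover $H$ is
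locally cyclic by Lemma \ref{lma:periph}, so $H_2(H;M_0)=0$. Otherwise, by the
same lemma, $H$ fixes one point of $\Pi$ and acts freely on the others. The first
and last maps of the sequence are then isomorphisms. In both cases the middle
term vanishes.

For the last assertions, take $H$ trivial, and recall that a splitting over $H$
provides a set $B$ such that $\delta B$ is $H$-finite while neither $B$ nor its
complement is \cite[\S\,8]{SW}.
\end{proof}

\begin{lemma}\label{lma:cap}
Let $a$ be a $1$-cochain such that $\delta a$ is finite. Assume that $a$ meets at
most one peripheral plane in an infinite set. Then $\delta a=\delta c$ for some
finite $1$-cochain $c$.
\end{lemma}

\begin{proof}
The cochain $\delta a$ defines a class in $H^2(G;\F G)$. We have
$H^2(G,\PPP;\F G)\cong H_1(G;\F G)=0$, so duality gives an exact sequence
\begin{equation}\label{eq:H2}
0\to H^2(G;\F G)\to\bigoplus_{P}H^2(P;\F G)=\bigoplus_{\Pi}\F\to\F,
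\end{equation}
whose last map is the sum of the coordinates. The coordinate of $[\delta a]$ at
a peripheral plane is the parity of the number of its squares which belong to
$\delta a$. It vanishes if $a$ meets this plane in a finite set. So at most one
coordinate is non-zero, and then all of them vanish because their sum does.
\end{proof}

\subsection{A criterion for relative hyperbolicity}

\begin{proposition}\label{prop:criterion}
Assume that there is a constant $C$ with the following property: for every finite
$1$-cochain $a$, there is a finite set $K\subset G$ such that
\begin{equation}\label{eq:linear}
|a+\delta K|\le C\,|\delta a| .
\end{equation}
Then $G$ is hyperbolic relative to $\PPP$.
\end{proposition}

\begin{proof}
Let $\widehat X$ be obtained from $X$ by coning off the $1$-skeleton of each
peripheral plane. Then $H_1(\widehat X;\F)=0$. The $2$-cells of $\widehat X$ have
bounded perimeter, and each edge lies on finitely many of them.

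We first establish a linear isoperimetric inequality. Let $C_*$ be the mapping
cone of the natural map from the direct sum of the chain complexes of the
peripheral planes to $F_*$. In degrees at most two, it is the chain complex of
$\widehat X$ relative to the cone points. Let $D_k$ be the module of finite
$(3-k)$-cochains on $F_*$.

The cap product induces an isomorphism in homology between $D_*$ and $C_*$.
Both complexes are homotopy equivalent to bounded complexes of projective
modules. So there are $G$-chain maps $\varphi:C_*\to D_*$ and $\psi:D_*\to C_*$
and a $G$-homotopy $h$ between $\psi\varphi$ and the identity. In each degree,
these are maps between finitely generated free modules, so they multiply
$|\cdot|$ by a bounded factor.

Let $z$ be a $1$-cycle of $\widehat X$. It is a boundary, so
$\varphi(z)=\delta a$ with $a$ finite, and by \eqref{eq:linear} we may assume
that $|a|\le C|\varphi(z)|$. Then $z=\partial(\psi(a)+h(z))$. Hence
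\begin{equation}\label{eq:isop}
z=\partial\sigma\quad\text{with}\quad|\sigma|\le C'|z|,
\end{equation}
where $C'$ does not depend on $z$.

The $1$-skeleton of $\widehat X$ is fine, by the argument of \cite{MP}. Indeed,
let $z$ be a circuit through an edge $e$ and let $\sigma$ be as in
\eqref{eq:isop}. Let $\sigma_0$ consist of the cells of $\sigma$ which can be
reached from $e$ through cells of $\sigma$ sharing edges. Then
$\partial\sigma_0$ is a non-zero cycle contained in $z$, so it is equal to $z$.
Given $e$ and $|z|$, there are finitely many possible chains $\sigma_0$.

It remains to see that this graph, with its metric $\hat d$, is hyperbolic. A
\emph{$t$-detour} is a path $\gamma$ whose endpoints $x,y$ are joined by a
geodesic $\alpha$ containing a point $p$ at distance at least $t$ from $\gamma$.
By a theorem of Bonk \cite{Bo}, a geodesic space is hyperbolic if the infimal
length of $t$-detours grows superlinearly with $t$.

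Given a $t$-detour, consider the Lipschitz map
\[
\Psi=\bigl(\hat d(\cdot,x)-\hat d(p,x),\ \hat d(\cdot,p)\bigr)
\]
to $\R^2$. It sends $\alpha$ homeomorphically onto an arc of the graph of
$s\mapsto|s|$ which contains the part above $[-t,t]$. It sends $\gamma$ into
$\R\times[t,\infty)$. So the image of the loop $\alpha\cup\gamma$ has odd
winding number around every point of the triangle $\{(s,u):|s|<u<t\}$, whose
area is $t^2$. The image of the boundary of a $2$-cell has bounded diameter, and
its winding number vanishes outside its convex hull. Any $2$-chain bounded by
the loop therefore has at least $ct^2$ cells, with $c>0$ uniform. By
\eqref{eq:isop}, the length of $\gamma$ is at least $c't^2$.

Thus $G$ acts on a fine hyperbolic graph with finite quotient and trivial edge
stabilizers, and the infinite vertex stabilizers are the conjugates of the
members of $\PPP$. This is Bowditch's definition of relative hyperbolicity
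\cite{Bow2}.
\end{proof}

\section{Random minimal walls}\label{sec:walls}

In this section and the next, we assume that no constant $C$ satisfies the
hypothesis of Proposition \ref{prop:criterion}. We first construct an invariant
measure on walls. We then describe the typical wall at infinity, and the relative
position of two walls.

\subsection{Construction}
For a $1$-cochain $a$, let $V(a)$ be the set of endpoints of its edges. A
\emph{wall} is a non-zero $1$-cocycle $w=\delta A$. Its \emph{sides} are $A$ and
$G\setminus A$.

Choose geodesic edge paths $\gamma_{xy}$ from $x$ to $y$ such that
$\gamma_{gx,gy}=g\gamma_{xy}$. Let $a(x,y)\in\{0,1\}$ be the parity of the number
of edges of $a$ on $\gamma_{xy}$. For a wall, $w(x,y)=1$ exactly when $w$
separates $x$ from $y$. Fix $\lambda>0$ so small that
$\sum_{k\ge2}k(D\lambda)^{k-1}\le1/3$. The \emph{area} of a finite cochain is
\[
\Phi(a)=\sum_{(x,y)\in G\times G}\lambda^{d(x,y)}a(x,y).
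\]
At most $2kD^{k-1}$ oriented geodesics of length $k$ contain a given edge, so
this sum is finite. For a finite set $K\subset G$ and any cochain $a$, set
\[
\Delta_K(a)=\sum_{(x,y):\ \delta K(x,y)=1}\lambda^{d(x,y)}\bigl(1-2a(x,y)\bigr).
\]
This is a continuous function of $a$ in the product topology. It is equal to
$\Phi(a+\delta K)-\Phi(a)$ when $a$ is finite.

A wall $w$ is \emph{minimal} if $\Delta_K(w)\ge0$ for every finite $K$. In the
sum $\Delta_K(w)$, the pairs at distance one contribute
$2\lambda(|\delta K|-2|\delta K\cap w|)$, and the others at most
$2\lambda|\delta K|/3$. So a minimal wall satisfies
\begin{equation}\label{eq:qmin}
|\delta K\cap w|\le\tfrac23\,|\delta K|\qquad\text{for every finite }K\subset G.
\end{equation}

Let $U$ be the compact open set of cochains $a$ such that $1\in V(a)$.

\begin{proposition}\label{prop:measure}
There is a $\sigma$-finite $G$-invariant measure $\mu$ on the set of minimal
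walls such that $\mu(U)=1$. Moreover, there are finite cochains $a_k$ such that
$\mu|_U$ is the weak limit of the laws of $x^{-1}a_k$, where $x$ is uniform in
$V(a_k)$.
\end{proposition}

\begin{proof}
For each $k$, there is a finite cochain $a_k$ such that
$|a_k+\delta K|>k|\delta a_k|$ for all finite $K$. Adding a coboundary, we may
assume that $\Phi(a_k)\le\Phi(a_k+\delta K)+1/k$ for all finite $K$.

Let $\mu_k$ be the sum of the Dirac masses at the translates $ga_k$, $g\in G$,
divided by $|V(a_k)|$. It is invariant, and its restriction to $U$ is the law in
the statement. The translates of $U$ cover the space of non-zero cochains. So a
subsequence converges vaguely to an invariant Radon measure $\mu$ with
$\mu(U)=1$.

For every $2$-cell $c$,
\[
\mu_k\{a:c\in\delta a\}\le|\delta a_k|/|V(a_k)|\le D/k,
\]
so $\mu$ is carried by walls. For $\ep>0$, the open set $\{\Delta_K<-\ep\}$ is
$\mu_k$-null as soon as $k>1/\ep$. So it is $\mu$-null, and almost every wall is
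minimal.
\end{proof}

We will repeatedly use the following form of the mass transport principle. All
the assignments to which it is applied are Borel.

\begin{lemma}\label{lma:mtp}
Let $G$ act on a $\sigma$-finite measure space $(Z,\nu)$, preserving $\nu$.
Assume that we have assigned, measurably and equivariantly, a family $\CCC(z)$ of
disjoint infinite subsets of $G$ to each $z\in Z$, and a finite non-empty set
$T(z,C)\subset G$ to each $C\in\CCC(z)$. If
$\nu\{z:1\in\bigcup\CCC(z)\}<\infty$, then $\CCC(z)$ is empty for almost every
$z$.
\end{lemma}

\begin{proof}
Set $f(z,x,y)=1/|T(z,C)|$ if $x\in C$ and $y\in T(z,C)$ for some
$C\in\CCC(z)$, and $f(z,x,y)=0$ otherwise. By invariance,
\[
\int\sum_x f(z,x,1)\,d\nu=\int\sum_y f(z,1,y)\,d\nu<\infty .
\]
The first integrand is infinite whenever $1$ belongs to some $T(z,C)$. So this
event is null, and so are its translates.
\end{proof}

\subsection{Walls at infinity}
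Let $R_0\ge1$ be an integer which bounds the diameters of the $2$-cells of $X$.

\begin{defn}
A minimal wall $w$ is \emph{good} if $\Lambda(V(w))$ is a single point $\xi(w)$
and, for every integer $R\ge R_0$, each component of the graph $V(w)_R$ is
infinite and one-ended. We call $\xi(w)$ the \emph{center} of $w$.
\end{defn}

\begin{proposition}\label{prop:good}
Almost every wall is good.
\end{proposition}

\begin{proof}
We write $\Lambda(w)$ for $\Lambda(V(w))$ and fix $R\ge R_0$.

\smallskip\noindent{\bf 1.} \emph{The components of $V(w)_R$ are infinite.}
The edges of $w$ with endpoints in a given component form a non-zero cocycle. If
it were finite, it would be of the form $\delta K$ with $K$ finite, by Lemma
\ref{lma:nosep}. This would contradict \eqref{eq:qmin}.

\smallskip\noindent{\bf 2.} \emph{Almost surely, they have at most two ends.}
Under $\mu|_U$, the component of $1$ is a local limit of the finite graphs
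$V(a_k)_R$. These form a hyperfinite family by Lemma \ref{lma:finite}(1). The
limit is therefore a hyperfinite unimodular random graph \cite{Sc}, and such a
graph has at most two ends \cite[\S\,8]{AL}. By invariance, this holds for all
the components.

\smallskip\noindent{\bf 3.} \emph{Almost surely, $|\Lambda(w)|\le2$.}
If $w\in U$ has three limit points, then there is $R'$ such that $1$ is
$(R',N)$-branching in $V(w)$ for every $N$. Being $(R',N)$-branching is an open
condition. By Lemma \ref{lma:finite}(2) and Proposition \ref{prop:measure}, its
measure tends to $0$ as $N$ tends to infinity.

\smallskip\noindent{\bf 4.} \emph{Almost surely, $w$ meets at most one
peripheral plane in an infinite set.}
If $w$ meets two of them, $Q$ and $Q'$, in infinite sets, then $\Lambda(w)$
consists of their two limit points. So $\{Q,Q'\}$ is determined by $w$, by Lemma
\ref{lma:periph}. The set of points of $G$ which minimize
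$d(\cdot,Q)+d(\cdot,Q')$ is finite by \eqref{eq:diverge}. Lemma \ref{lma:mtp},
with $\CCC(w)=\{V(w)\}$, shows that this case is negligible.

\smallskip\noindent{\bf 5.} \emph{Almost surely, no component is two-ended.}
Let $C$ be a two-ended component. Let $r$ be the least integer for which some
ball $B_C(x,r)$ of the graph $C$ separates the two ends, and let $T$ be the set
of all such points $x$. By Lemma \ref{lma:mtp}, we may assume that $T$ is
infinite, so it accumulates at an end $\omega$ of $C$.

For $x\in T$, let $W_x$ be the component of $C\setminus B_C(x,r)$ which contains
$\omega$. Let $w_x$ be the set of edges of $w$ with an endpoint in $W_x$. On a
$2$-cell with no vertex in $B_C(x,r)$, the cochain $w_x$ coincides either with
$w$ or with $0$. So $\delta w_x$ is supported within a fixed distance of $x$, and
there are finitely many possibilities for it up to translation. By Step 4 and
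Lemma \ref{lma:cap}, there is $L$ such that $\delta w_x=\delta c_x$ with
$|c_x|\le L$ for all $x\in T$.

For $x,x'\in T$, the cochain $m=w_x+w_{x'}$ is finite and contained in $w$. Fix
$x$ and let $x'$ tend to $\omega$. Any given vertex of $C$ is joined to the other
end by a ray, which eventually avoids $B_C(x',r)$; so this vertex eventually lies
outside $W_{x'}$. Therefore $|m|$ tends to infinity. Now $m+c_x+c_{x'}$ is a
finite cocycle, so it is equal to $\delta K$ with $K$ finite. We obtain
\[
|\delta K\cap w|\ge|m|-2L\qquad\text{and}\qquad|\delta K|\le|m|+2L,
\]
which contradicts \eqref{eq:qmin} when $|m|$ is large.

\smallskip\noindent{\bf 6.} \emph{Almost surely, $|\Lambda(w)|=1$.}
Assume that $\Lambda(w)$ has two points, and let $C$ be a component of
$V(w)_{R_0}$. Take neighborhoods of the two points in $Y\cup\partial Y$ with
disjoint closures. They contain all but finitely many points of $Co$, and only
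finitely many edges of $C$ go from one to the other. Since $C$ is one-ended, it
accumulates at only one of the two points. Let $\eta$ be the other one.

Then $b_\eta(xo,o)$ tends to $+\infty$ as $x$ tends to infinity in $C$. So, for a
constant $\kappa$ which depends only on $Y$, the set
\[
\{x\in C:\ b_\eta(xo,yo)\le\kappa\text{ for all }y\in C\}
\]
is finite and non-empty. By Lemma \ref{lma:mtp}, this case is negligible.
\end{proof}

\subsection{Nestedness}
Say that a set $S\subset G$ \emph{lies on} the side $A'$ of a wall if
$S\setminus A'$ is finite. We say that a wall $w$ lies on $A'$ if $V(w)$ does.
Note that each side of a good wall $w$ contains infinitely many points of
$V(w)$.

\begin{proposition}\label{prop:nested}
Let $w$ and $w'$ be good walls with distinct centers. Then $w$ lies on one side
of $w'$. Moreover, $w$ and $w'$ are \emph{nested}: some side of $w$ is disjoint
from some side of $w'$.
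\end{proposition}

\begin{proof}
For $R\ge R_0$, the set $F_R$ of points of $V(w)$ within distance $R$ of $V(w')$
is finite by \eqref{eq:diverge}. Two adjacent vertices of $V(w)_R\setminus F_R$
are on the same side of $w'$. Each component of $V(w)_R$ is locally finite and
one-ended, so it lies on one side of $w'$.

Any two components of $V(w)_{R_0}$ are contained in a single component of
$V(w)_R$ for $R$ large, so they lie on the same side. All but finitely many of
them avoid $F_{R_0}$ and are contained in that side. This proves the first
assertion.

By symmetry, we may choose sides $A$ of $w$ and $A'$ of $w'$ such that
$V(w)\cap A'$ and $V(w')\cap A$ are finite. Set $K=A\cap A'$ and
$K^*=G\setminus(A\cup A')$. The set $K^*$ is infinite. An edge of $\delta K$
either belongs to $w$ and has an endpoint in $A'$, or belongs to $w'$ and has an
endpoint in $A$. So $\delta K$ is finite, and $K$ is finite by Lemma
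\ref{lma:nosep}.

Let $x\in K$ and $y\notin K$. Then $w(x,y)+w'(x,y)$ is equal to $2$ if
$y\in K^*$, and to $1$ otherwise. By minimality,
\[
0\le\Delta_K(w)+\Delta_K(w')=-4\sum_{x\in K,\ y\in K^*}\lambda^{d(x,y)} .
\]
Hence $K$ is empty.
\end{proof}

\section{The linear inequality}\label{sec:ineq}

We now show that the measure $\mu$ cannot exist. We discard the walls which are
not good. The center $\xi$ is then an equivariant map to $\partial Y$, and we
argue according to whether some fiber of $\xi$ has positive measure.

\subsection{The diffuse case}
We use the following consequence of the Rips machine \cite{BF}, in the form
proved by Guirardel for finitely generated groups
\cite[Thm.\,5.1, Cor.\,5.2]{Gu}.

\begin{theorem}\label{thm:rips}
A finitely generated torsion-free group which acts on an $\R$-tree with
unbounded orbits and trivial arc stabilizers splits over an abelian, possibly
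trivial, subgroup.
\end{theorem}

\begin{proposition}\label{prop:atom}
There is a point $\xi_0\in\partial Y$ such that $\mu\{w:\xi(w)=\xi_0\}>0$.
\end{proposition}

\begin{proof}
Assume not. Then almost every pair of walls has distinct centers, and is nested
by Proposition \ref{prop:nested}. Let $W(x,y)$ be the set of walls which separate
$x$ from $y$. Then $\rho(x,y)=\mu(W(x,y))$ is a finite invariant pseudometric on
$G$.

Four points can be split into two pairs in three ways, and two walls which
realize different splittings are not nested. So at most one splitting is realized
with positive measure. It follows that $\rho$ satisfies the four-point condition
of trees. Therefore $G$ acts on an $\R$-tree $\mathcal T$ which contains the
metric quotient of $(G,\rho)$ and is the union of the segments $[x,y]$,
$x,y\in G$ \cite[Chap.\,2]{Ch}. We check the two hypotheses of Theorem
\ref{thm:rips}.

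\smallskip\noindent\emph{Arc stabilizers are trivial.}
The length of $[x,y]\cap[x',y']$ is
\[
\tfrac12\,\bigl|\rho(x,y')+\rho(x',y)-\rho(x,x')-\rho(y,y')\bigr| .
\]
Only walls which separate both pairs contribute to this expression, so it is at
most $\mu(W(x,y)\cap W(x',y'))$.

Assume that $g\ne1$ fixes an arc. Shortening it, we may assume that it has length
$\ell>0$ and is contained in some $[x,y]$. With $W=W(x,y)$, we obtain
$\mu(W\cap g^kW)\ge\ell$ for all $k$. By the mean ergodic theorem, the averages
of the indicator functions of the sets $g^kW$ converge to a non-zero
$g$-invariant function $f\in L^2(\mu)$.

The image of $f^2\mu$ under $\xi$ is a non-zero finite $g$-invariant measure on
$\partial Y$. By the convergence property, it is carried by the one or two fixed
points of $g$. So it has an atom, contrary to our assumption.

\smallskip\noindent\emph{Orbits are unbounded.}
Let $\tilde\mu$ be the measure on the set of sides obtained by lifting $\mu$ to
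this double cover. Let $u_x$ be the function $A\mapsto\mathbf 1_A(x)$. The group
acts isometrically on the affine Hilbert space $u_1+L^2(\tilde\mu)$, and
$\|u_x-u_y\|^2=2\rho(x,y)$.

Assume that $\rho$ is bounded. Then this action has a fixed point $\phi$.
Averaging it with $A\mapsto1-\phi(G\setminus A)$, we may assume that
$\phi(A)+\phi(G\setminus A)=1$. The set $\mathcal S=\{\phi\le1/2\}$ is invariant
and contains a side of almost every wall. Moreover,
\begin{equation}\label{eq:thin}
\tilde\mu\{A\in\mathcal S:1\in A\}\le4\,\|u_1-\phi\|^2<\infty .
\end{equation}

Let $Z$ be the set of pairs $(A,A')\in\mathcal S\times\mathcal S$ such that
$A'\subset A$ and the set $T(A,A')=V(\delta A)\cap V(\delta A')$ is finite and
non-empty. There are adjacent vertices $x,y$ such that the sides in $\mathcal S$
which contain $x$ but not $y$ have positive measure. By nestedness, for almost
every pair of such sides, one contains the other. Together with
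\eqref{eq:diverge}, this shows that $Z$ has positive measure. On the other hand,
$\{(A,A')\in Z:1\in A'\}$ has finite measure by \eqref{eq:thin}. Lemma
\ref{lma:mtp}, with $\CCC(A,A')=\{A'\}$, shows that $Z$ is null. This
contradiction proves that $\rho$ is unbounded.

\smallskip
By Theorem \ref{thm:rips}, $G$ splits over an abelian subgroup, which contradicts
Lemma \ref{lma:nosep}.
\end{proof}

\subsection{The atomic case}
Let $\xi_0$ be given by Proposition \ref{prop:atom}, and let $H$ be its
stabilizer. For $\zeta\in G\xi_0$, let $\Omega_\zeta$ be the set of walls with
center $\zeta$. Walls in the same $\Omega_\zeta$ need not be nested. The next
lemma shows that, seen from the other walls, they behave as a single block.

\begin{lemma}\label{lma:block}
After removing an invariant null set of walls, the following holds. If
$\zeta\in G\xi_0$ and $w'$ is a wall with $\xi(w')\ne\zeta$, then all the walls
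of $\Omega_\zeta$ lie on the same side of $w'$.
\end{lemma}

\begin{proof}
For $w\in\Omega_{g\xi_0}$, let $T_w$ be the set of points of the coset $gH$ which
are closest to $V(w)$. This assignment is equivariant. By Lemma \ref{lma:mtp}, we
may assume that $T_w$ is always infinite; in particular $H$ is infinite. If
$H\cong\Z$, a choice of generator orders the cosets of $H$ equivariantly. By the
same lemma, we may then assume that $T_w$ has no smallest and no largest element.

Since $\Lambda(T_w)\subset\Lambda(V(w))$ is a single point, $H$ is not generated
by a loxodromic element. So it is parabolic and $\Lambda(H)=\{\xi_0\}$.

By equivariance, we may take $\zeta=\xi_0$. Let $w\in\Omega_{\xi_0}$, and let $A'$
be the side of $w'$ on which $w$ lies. We show that $H$ lies on $A'$, so that $A'$
does not depend on $w$.

By \eqref{eq:diverge}, every bounded neighborhood of $V(w')$ meets $H$ in a finite
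set. This has two consequences. First, $T_w$ lies on $A'$. Second, for each
$h\in H$, the sets $A'\cap H$ and $(A'\cap H)h$ have finite symmetric difference.

If $H\cong\Z$, then $T_w$ is unbounded in both directions, so $H$ lies on $A'$.
Otherwise, by Lemma \ref{lma:periph}, $H$ is a non-cyclic torsion-free abelian
group. Such a group has one end \cite[Thm.\,IV.6.10]{DD}, so the infinite set
$A'\cap H$ is cofinite in $H$.
\end{proof}

Say that two vertices are \emph{$\zeta$-equivalent} if almost no wall of
$\Omega_\zeta$ separates them. A $2$-cell is \emph{$\zeta$-central} if three of its
vertices are pairwise not $\zeta$-equivalent.

\begin{lemma}\label{lma:central}
The $\xi_0$-central cells form finitely many $H$-orbits.
\end{lemma}

\begin{proof}
There are finitely many $G$-orbits of cells. So it suffices to prove that three
vertices $x,y,z$ are pairwise inequivalent for at most one $\zeta\in G\xi_0$.

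Assume that this holds for two points $\zeta\ne\zeta'$. Say that a wall
\emph{isolates} one of the three vertices if it separates it from the two others.
At least two of the vertices are isolated by walls of $\Omega_\zeta$, and the same
holds for $\Omega_{\zeta'}$. So we may assume that $x$ is isolated both by
$w\in\Omega_\zeta$ and by $w'\in\Omega_{\zeta'}$.

Let $A$ and $A'$ be their sides containing $x$. Since the walls are nested, one of
these sides contains the other, and by symmetry we may assume that $A\subset A'$.
Then $w$ lies on $A'$.

Let $v\in\Omega_\zeta$ isolate another vertex, say $y$, and let $B$ be its side
containing $y$. We have $x\in A'\setminus B$, $y\in B\setminus A'$ and
$z\notin A'\cup B$. By nestedness, $B\cap A'=\emptyset$. So $v$ lies on
$G\setminus A'$, which contradicts Lemma \ref{lma:block}.
\end{proof}

\begin{proposition}\label{prop:cocompact}
Some minimal wall contains a non-zero $H$-finite cocycle.
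\end{proposition}

\begin{proof}
For an edge $e$, let $m(e)=\mu\{w\in\Omega_{\xi_0}:e\in w\}$. This function is
$H$-invariant. The sets $g\Omega_{\xi_0}$, $gH\in G/H$, are disjoint. Therefore,
if $E$ is the set of edges,
\begin{equation}\label{eq:sum}
\sum_{e\in H\backslash E}m(e)\le\sum_{e\in G\backslash E}\mu\{w:e\in w\}<\infty .
\end{equation}

Let $E_+=\{m>0\}$. The vertices of a cell which is not $\xi_0$-central fall into
at most two $\xi_0$-equivalence classes. The edges of $E_+$ on its boundary are
those which join the two classes. There is an even number of them, and they belong
to the same walls of $\Omega_{\xi_0}$, up to a null set.

Link two edges of $E_+$ if they lie on a common non-central cell, and call
\emph{bands} the classes of the equivalence relation which this generates. The
group $H$ permutes the bands. Each band is contained in a set of walls of positive
measure. The function $m$ is constant on a band, so every band is $H$-finite by
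\eqref{eq:sum}.

If some band has no edge on a central cell, then it is a cocycle and we are done.
Otherwise, there are finitely many $H$-orbits of bands by Lemma
\ref{lma:central}. Then $E_+$ is $H$-finite, and it contains almost every wall of
$\Omega_{\xi_0}$.
\end{proof}

We may now prove Theorem \ref{thm:weak}.

\begin{proof}[Proof of Theorem \ref{thm:weak}]
Assume that the hypothesis of Proposition \ref{prop:criterion} fails. Propositions
\ref{prop:atom} and \ref{prop:cocompact} provide a minimal wall $w$, an elementary
subgroup $H$ and a non-zero $H$-finite cocycle $\delta B\subset w$. By Lemma
\ref{lma:nosep}, we may assume that $B\subset HF$ for a finite set $F$.

Fix a point of $B$, and let $K_k$ be the ball of radius $k$ around it in the
subgraph induced on $B$. If $hf$ and $h'f'$ are adjacent, with $h,h'\in H$ and
$f,f'\in F$, then $h^{-1}h'$ belongs to the finite set $H\cap F\Sigma F^{-1}$. By
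Lemma \ref{lma:nil}, applied to the subgroup generated by this set, $|K_k|$ grows
at most polynomially. Hence
\[
\inf_k\,|K_{k+1}\setminus K_k|/|K_k|=0 .
\]

An edge of $\delta K_k$ which is not in $w$ has an endpoint in
$K_{k+1}\setminus K_k$. Since $G$ is non-amenable, there is $c>0$ such that
$|\delta K_k|\ge c|K_k|$ for all $k$. So, for some $k$, we have
$|\delta K_k\setminus w|<|\delta K_k|/3$, which contradicts \eqref{eq:qmin}.

The hypothesis of Proposition \ref{prop:criterion} is therefore satisfied, and $G$
is hyperbolic relative to $\PPP$.
\end{proof}

\section{Characterizations of three-manifold groups}\label{sec:final}

\subsection{Subgroups of hyperbolic groups}

\begin{proof}[Proof of Theorem \ref{thm:sub}]
The fundamental group of a closed hyperbolic $3$-manifold is a word hyperbolic
$PD_3$ group. Conversely, let $G$ be a $PD_3$ subgroup of a word hyperbolic group
$\Gamma$. It acts properly on a Cayley graph of $\Gamma$, and contains no $\Z^2$.
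It is not virtually nilpotent, since it would otherwise be virtually cyclic.

By Theorem \ref{thm:weak}, $G$ is word hyperbolic, and its boundary is $S^2$ by
\cite{BM}. Since $G$ is torsion-free, the action on $\HH^3$ given by Theorem
\ref{thm:cannon} is free.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:normal}]
Let $G$ be a normal $PD_3$ subgroup of a word hyperbolic group $\Gamma$. By Theorem
\ref{thm:sub} and Mostow rigidity, $\mathrm{Out}(G)$ is finite. So $G$ and its
centralizer generate a finite index subgroup of $\Gamma$. The centralizer of a
non-elementary subgroup of $\Gamma$ is finite.
\end{proof}

\subsection{Toral pairs}
We rely on the following three results.
\begin{enumerate}
\item[(a)] A torsion-free relatively hyperbolic pair which is a $PD_3$ pair has
Bowditch boundary homeomorphic to $S^2$ (Tshishiku and Walsh \cite{TW}).
\item[(b)] The Cannon conjecture implies that a group is Kleinian if it is
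hyperbolic relative to a non-empty family of free abelian subgroups, with Bowditch
boundary $S^2$ (Groves, Manning and Sisto \cite{GMS}).
\item[(c)] An orientable toral $PD_3$ pair splits as a finite graph of groups with
edge groups $\Z^2$, the members of $\PPP$ lying in vertex groups. Each vertex
group, together with its incident edge groups and its members of $\PPP$, is an
orientable toral $PD_3$ pair which is atoroidal or has an infinite cyclic normal
subgroup (Kropholler \cite{Kr}, Castel \cite{Ca}; see also \cite{Wall}).
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Assume first that $G$ is virtually nilpotent. If $\PPP$ is empty, then $G$ is
torsion-free of Hirsch length three, so it is the fundamental group of a closed
infranilmanifold of dimension three. Otherwise $G$ has cohomological dimension two
and contains $\Z^2$, so it is the group of the torus or of the Klein bottle. Then
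$H^2(G;\F G)=\F$. The sequence \eqref{eq:H2}, which holds for every toral pair,
shows that $\Pi$ has two elements. So $(G,\PPP)$ is realized by an interval bundle
over that surface.

Assume next that the pair is atoroidal and that $G$ is not virtually nilpotent. By
Theorem \ref{thm:weak}, $G$ is hyperbolic relative to $\PPP$. If $\PPP$ is empty, we
conclude by Theorem \ref{thm:sub}. Otherwise, $G$ is Kleinian by (a), (b) and
Theorem \ref{thm:cannon}.

By duality, the Euler characteristic of $G$ is half that of its boundary, so it is
zero. A compact core of $\HH^3/G$ is therefore bounded by tori, and $\HH^3/G$ has
finite volume. Its cusps correspond to the conjugacy classes of maximal subgroups
isomorphic to $\Z^2$. By atoroidality and Lemma \ref{lma:periph}, these classes are
in bijection with $\PPP$. So the compact core realizes the pair.

In general, consider the decomposition (c). The vertex groups act properly on the
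same space as $G$. A vertex group with an infinite cyclic normal subgroup is
elementary, hence virtually nilpotent by Lemma \ref{lma:nil}. So each vertex pair
falls under one of the two previous cases, and is realized by a compact aspherical
$3$-manifold with incompressible boundary tori.

Every isomorphism between the groups of two tori is induced by a homeomorphism. We
may therefore glue these manifolds as prescribed by the graph of groups. The result
is an aspherical manifold with fundamental group $G$ whose boundary represents
$\PPP$ \cite{SW}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:classes}]
In cases (1) and (2), the group acts properly on a Hadamard manifold of pinched
negative curvature, which has bounded geometry by volume comparison. In case (3),
the ambient group acts properly on a hyperbolic space of bounded geometry by a
theorem of Dahmani and Yaman \cite{DY}. Theorem \ref{thm:main} applies in each case.
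\end{proof}

The proof of Theorem \ref{thm:weak} needs the center of a wall to be equivariant,
and walls with distinct centers to diverge. The first property is lost for coarse
embeddings, and the second in higher rank. This suggests the following problems.

\medskip\noindent{\bf Questions.---}
\begin{enumerate}
\item \emph{Is a $PD_3$ group which embeds coarsely into some $\HH^n$ the
fundamental group of a closed $3$-manifold?}
\item \emph{Does Conjecture \ref{conj:wall} hold for linear groups?}
\end{enumerate}

\end{document}
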